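\documentclass[reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[unicode]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{question}{Question}[section]

\newcommand{\sphere}{\mathbb S^3}
\newcommand{\rnbhd}[1]{\mathfrak N(#1)}
\newcommand{\MCG}[1]{\mathcal{MCG}(#1)}
\newcommand{\Tw}[1]{\mathrm{Tw}(#1)}
\newcommand{\Asys}{\mathcal A}
\numberwithin{equation}{section}

\title[Surfaces and handlebodies with the same exterior]{Rigidity of knotted surfaces and handlebodies up to twisting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A knot is determined by its exterior, but a knotted surface or handlebody of higher genus is not: twisting its handles along a disk or an annulus often gives infinitely many others with the same exterior. We show that, apart from twisting, the ambiguity is bounded in terms of the genus alone. For every $g$ there is a number $N(g)$ such that the closed surfaces of genus $g$ in the $3$-sphere with a given exterior form at most $N(g)$ classes under twisting. The same holds for handlebody-knots and handlebody-links, and no hypothesis is placed on the exterior. As a consequence, the exterior of a hyperbolic handlebody-knot of genus $g$ is shared either by infinitely many handlebody-knots or by at most $N(g)$, and we give a criterion that separates the two cases.
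\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

By the Gordon--Luecke theorem \cite{GL}, a knot in $\sphere$ is determined, up to mirror image, by its exterior. Links are less rigid. One may twist along a disk bounded by an unknotted component, as Whitehead \cite{Whi} did, or along an annulus spanned by two components; the link usually changes, while its exterior does not. Gordon \cite{Gor} proved that only finitely many links share an exterior once such twists are excluded, and Martelli \cite{Mar} showed that the links with a given exterior form finitely many classes under twisting.

A \emph{handlebody-link} $V\subset\sphere$ is a disjoint union of handlebodies of positive genus, and it is a \emph{handlebody-knot} if it is connected. Inequivalent handlebody-knots with homeomorphic exteriors were found by Suzuki \cite{Suz}, Motto \cite{Mot}, Lee--Lee \cite{LL} and Bellettini--Paolini--Wang \cite{BPW}. In genus two, the classification of essential annuli by Koda--Ozawa \cite{KO} has led to several rigidity results. These include the finiteness of symmetry groups by Funayoshi--Koda \cite{FK}, the uniqueness of annuli and the computation of symmetry groups by Wang \cite{Wan}, and the solution of the exterior problem in the presence of a type $4$-$1$ annulus by Koda--Ozawa--Wang \cite{KOW}. The last paper asks what is lost in passing from a handlebody-knot to its exterior. In view of the case of links, we pose the question as follows.

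\begin{question}\label{ques:finite}
Do the handlebody-knots with a given exterior form finitely many classes under twisting? If so, is the number of classes bounded in terms of the genus?
\end{question}

A handlebody-link is determined by its boundary, and most closed surfaces in $\sphere$ bound a handlebody on neither side. This leads to a more general question.

\begin{question}\label{ques:surface}
To what extent is a closed surface in $\sphere$ determined by the $3$-manifolds into which it cuts $\sphere$?
\end{question}

The present paper answers both questions in every genus. Closed surfaces may be disconnected but have no sphere components, and the \emph{genus} of a closed surface or handlebody-link is the sum of the genera of its components. The \emph{exterior} of a closed surface $\Sigma\subset\sphere$ is $\sphere$ cut open along $\Sigma$. We write $T_a$ for the Dehn twist about a curve $a$.

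\begin{definition}[\textbf{Twisting}]\label{def:twisting}
A \emph{constituent} of $\Sigma$ is a surface $\Sigma_0$ obtained from $\Sigma$ by a finite, possibly empty, sequence of compressions in $\sphere$, sphere components being discarded as they appear. A \emph{twisting surface} is a disk or annulus $A$ properly embedded in the closure $R$ of a component of $\sphere-\Sigma_0$, with $\partial A$ in the part of $\Sigma$ untouched by the compressions. Set $\sigma_A=T_a$ if $\partial A=a$, and $\sigma_A=T_aT_b^{-1}$ if $\partial A=a\cup b$, with signs taken from the orientation of $\partial R$. To \emph{twist} $\Sigma$ along $A$ is to cut $\sphere$ along $\Sigma$ and reglue after applying $\sigma_A^{\pm1}$.
\end{definition}

Since $\sigma_A$ extends over $R$, the reglued manifold is again $\sphere$, and the new surface has the same exterior as $\Sigma$. In a picture, the tubes of $\Sigma$ passing through $A$ receive a full twist. The constituent and $A$ survive the regluing, so the move is reversible. A \emph{twist class} is a class of the equivalence relation generated by isotopy and twisting.

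\begin{theorem}\label{teo:surface}
For every $g$ there is a number $N(g)$ such that, for any $3$-manifold $X$, the closed surfaces of genus $g$ in $\sphere$ with exterior homeomorphic to $X$ form at most $N(g)$ twist classes.
\end{theorem}

For a handlebody-link $V$ with exterior $E(V)=\overline{\sphere-V}$, compressions on one side suffice. A \emph{constituent} $V_0$ of $V$ is obtained by cutting $V$ successively along essential disks and discarding balls. A twist $h$ of $E(V_0)$ along a twisting surface $A\subset E(V_0)$ then replaces $V$ with $V_0\cup h(V-V_0)$. Twist classes of handlebody-links refer to these moves only.

\begin{theorem}\label{teo:handlebody}
For any $3$-manifold $E$, the handlebody-links of genus $g$ with exterior homeomorphic to $E$ form at most $N(g)$ twist classes.
\end{theorem}

Call a twisting surface $A\subset E(V_0)$ \emph{effective} if $\partial A$ does not bound a disk, a pair of disks, or an annulus in $V$. For anannular exteriors, we obtain a statement about isotopy classes.

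\begin{theorem}\label{teo:dichotomy}
Suppose $E$ is the exterior of a handlebody-link of genus $g$ and contains no essential disk or annulus; for instance, $E$ is hyperbolic. If some handlebody-link with exterior $E$ has an effective twisting surface, then infinitely many inequivalent handlebody-links have exterior $E$. Otherwise, at most $N(g)$ do.
\end{theorem}

The three theorems rest on a result about arbitrary embeddings in $\sphere$. Given an embedding $M\subset\sphere$ of a compact $3$-manifold, a \emph{meridian} is an essential curve on $\partial M$ that bounds a disk in $\overline{\sphere-M}$.

\begin{theorem}\label{teo:meridian}
For every $g$ there is a number $N_0(g)$ with the following property. Let $M$ be a non-empty compact orientable $3$-manifold whose components are irreducible and $\partial$-irreducible and are neither closed nor balls, and suppose $\partial M$ has genus at most $g$. Then there is a set $\mathcal S$ of at most $N_0(g)$ curves on $\partial M$ such that every embedding of $M$ in $\sphere$ has a meridian of the form $h(c)$, where $c\in\mathcal S$ and $h$ is a product of twists of $M$ along annuli.
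\end{theorem}

Theorem \ref{teo:meridian} has two close predecessors. For atoroidal, anannular $M$ with handlebody complement, a finite set of curves is provided by Lackenby \cite{Lac}. Matou\v{s}ek--Sedgwick--Tancer--Wagner \cite{MSTW2} show that if $M$ embeds in $\sphere$, then \emph{some} embedding has a meridian whose length is bounded in terms of a triangulation of $M$. We borrow three ideas from \cite{MSTW2}: the use of Li's planar surfaces \cite{Li2}, a maximal system of annuli, and the untangling of curves \cite{MSTW1} inside an $I$-bundle. Estimates from normal surface theory depend on the triangulation, so they cannot give a bound in terms of $g$. We instead compare the planar surfaces of two embeddings with each other, as in \cite{GL}, and show that their most frequent meridians intersect boundedly many times after twisting. The argument uses no classification of annuli, and we do not attempt to make the constants explicit.

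The paper is organized as follows. Section \ref{sec:prelim} fixes the notation and collects lemmas on disks and curves. Section \ref{sec:planar} studies how two planar surfaces intersect, and Section \ref{sec:meridians} proves Theorem \ref{teo:meridian}. Theorems \ref{teo:surface} and \ref{teo:handlebody} are deduced in Section \ref{sec:exteriors}. Section \ref{sec:finiteness} contains the proof of Theorem \ref{teo:dichotomy} and some examples.

\section{Preliminaries}\label{sec:prelim}

We work in the smooth category, allowing corners. Surfaces in a $3$-manifold are compact, orientable and properly embedded, and curves are simple and closed. We write $\rnbhd{Y}$ for a regular neighborhood of $Y$, $|Y|$ for its number of components, and $i(\cdot,\cdot)$ for the geometric intersection number. A \emph{multicurve} is a possibly empty union of disjoint essential curves; on a closed surface of genus at most $g$, its components fall into at most $3g$ isotopy classes. The letters $K,K_1,K_2,\dots$ denote constants depending only on $g$. Until the end of Section \ref{sec:meridians}, $M$ is as in Theorem \ref{teo:meridian}.

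\subsection{Twists}
Let $A$ be a disk or annulus in a compact oriented $3$-manifold $X$. A \emph{twist along} $A$ is a homeomorphism supported in $\rnbhd A=A\times[0,1]$ that rotates $A\times\{t\}$ through the angle $\pm2\pi t$. It restricts to $\sigma_A^{\pm1}$ on $\partial X$. We denote by $\Tw X$ the group generated by these twists and the homeomorphisms isotopic to the identity.

Hong--McCullough \cite{HM} prove that, for connected $X$, twists along spheres, disks, annuli and tori generate a subgroup of finite index in the mapping class group $\MCG X$. Twists along spheres and tori are the identity on $\partial X$, so we have the following.

\begin{lemma}\label{lm:finite_index}
For connected $X$, the image of $\Tw X$ in $\MCG{\partial X}$ has finite index in the image of $\MCG X$.
\end{lemma}

\subsection{Reducing disks}
A circle or arc in a surface is \emph{inessential} if it cuts off a disk. A \emph{reducing disk} for a surface $P\subset M$ is a compressing or $\partial$-compressing disk $D$. Its \emph{trace} is the essential circle or arc $D\cap P$, and its \emph{foot} is $D\cap\partial M$, which is empty or an arc.

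We say $P$ is \emph{essential} if it has no reducing disk and no disk or sphere component. We say $P$ is \emph{strongly irreducible} if it is connected and separating, has reducing disks on both sides, and any two reducing disks on opposite sides intersect. The latter property is called $\partial$-strong irreducibility in \cite{Li2}.

\begin{lemma}\label{lm:innermost}
Let $P,Q\subset M$ be transverse surfaces. If some component of $P\cap Q$ is inessential in $Q$ and essential in $P$, then some component of $P\cap Q$ is the trace of a reducing disk for $P$.
\end{lemma}
\begin{proof}
Among the disks cut off from $Q$ by such components, choose a minimal one $D$, cut off by $\alpha$. The other components of $P\cap D$ are inessential in $P$. If there are any, one of them, $\beta$, cuts off from $P$ a disk $D'$ with interior disjoint from $D$. Replace the subdisk of $D$ cut off by $\beta$, on the side away from $\alpha$, with $D'$, and push it off $P$. This keeps $\alpha$ and decreases $|P\cap D|$. Repeating, we obtain a reducing disk with trace $\alpha$.
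\end{proof}

Let $P,Q$ be transverse, and let $\Gamma\subset\partial M$ be a multicurve missing $\partial P\cap\partial Q$. The points of $\partial P\cap\partial Q$ cut $\partial P$ and $\partial Q$ into arcs, which we call \emph{edges}; curves containing no such point are ignored. An edge is \emph{free} if it is homotopic in $\partial M$, relative to its endpoints, to a path disjoint from $\Gamma$.

\begin{lemma}\label{lm:cleaning}
Let $P$ be connected, with at least two boundary curves, all essential in $\partial M$. Suppose every component of $P\cap Q$ inessential in $Q$ is inessential in $P$. Then an isotopy of $P$ removes all these components, and possibly others, without creating new ones or changing which of the remaining ones are essential in $P$. It does not increase the number of non-free edges of $\partial P$ or of $\partial Q$.
\end{lemma}
\begin{proof}
Choose a component that cuts off a minimal disk $D_Q$ from $Q$, and let $D_P$ be the disk it cuts off from $P$. Then $D_P\cup D_Q$ is a sphere or a properly embedded disk, so it cuts off a ball from $M$. The connected surface $P-D_P$ lies outside this ball, since it contains an essential curve of $\partial M$. Isotope $D_P$ across the ball and slightly past $D_Q$. This removes the components lying in $D_P$ and leaves the others unchanged.

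Each new edge is homotopic, relative to its endpoints, to a concatenation of old edges, and distinct new edges use distinct old ones. As a concatenation of free edges is free, the number of non-free edges does not increase. Now repeat.
\end{proof}

\subsection{Curves on surfaces}
A \emph{system} in a compact surface $G$ is a union of disjoint circles and properly embedded arcs. The next lemma is proved in \cite{MSTW1} with an arbitrary homeomorphism fixing $\partial G$. We need a product of Dehn twists, which makes a difference when $G$ is non-orientable.

\begin{lemma}\label{lm:untangle_surface}
Let $G$ be a compact connected surface, orientable or not, with non-empty boundary and genus at most $g+1$. Let $p,q\subset G$ be systems with no common endpoints. Then there is a homeomorphism $\psi$ of $G$, isotopic relative to $\partial G$ to a product of Dehn twists, such that $\psi(p)$ and $q$ are transverse and meet in at most $K_1|p||q|$ points.
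\end{lemma}
\begin{proof}
We use the following facts on the mapping class group of $G$ relative to $\partial G$; see \cite{Lic,Stu,KOm}. It is generated by Dehn twists if $G$ is orientable or has non-orientable genus one. Otherwise, Dehn twists generate a subgroup of index two that contains no crosscap slide.

For planar $G$, the lemma is \cite[Theorem 1.1]{MSTW1}, which gives a homeomorphism fixing $\partial G$ and a constant independent of $|\partial G|$. We induct on the genus. Choose a curve $x_0\subset G$ that is non-separating if $G$ is orientable, and one-sided otherwise. In non-orientable genus at least two, we also require $G-x_0$ to be non-orientable. Let $\xi\in H_1(G;\mathbb Z_2)$ be its class.

\smallskip
\centerline{\textbf{Claim: curves representing $\xi$ are related by Dehn twists.}}
The class $\xi$ determines whether a curve representing it is one-sided, and whether its complement is orientable. When the complement is orientable, $\xi$ also determines the induced orientation of $\partial G$, up to a global sign. By the classification of surfaces, two curves representing $\xi$ are therefore related by a homeomorphism fixing $\partial G$. In non-orientable genus at least two, each such curve is preserved by a crosscap slide. Composing with this slide if necessary, we obtain a product of Dehn twists.

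\smallskip
\centerline{\textbf{Claim: some curve representing $\xi$ meets $p$ at most $2|p|$ times.}}
Let $x$ represent $\xi$ and minimize $|x\cap p|$. Suppose $u,v,w$ are consecutive points of $x$ on a component of $p$. Surger $x$ along the segment $uv$, which removes the crossings $u,v$. If the result has two components, they run along opposite sides of $uv$. In that case, join the component through $w$ to the other one by a band running beside the segment $vw$. Either way, we obtain a curve representing $\xi$ with fewer crossings, a contradiction.

\smallskip
Apply the second claim to $p$ and to $q$. By the first claim, after applying a product of Dehn twists to $p$, a single curve $x$ representing $\xi$ meets $p$ at most $2|p|$ times and $q$ at most $2|q|$ times, in distinct points. Cutting along $x$ gives a connected surface of smaller genus with systems of at most $3|p|$ and $3|q|$ components, and the induction hypothesis applies.
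\end{proof}

\begin{lemma}\label{lm:count}
Let $F$ be a closed oriented surface of genus at most $g$, let $\Gamma\subset F$ be a multicurve, and let $\Lambda\leq\MCG F$ consist of products of Dehn twists about components of $\Gamma$. Let $\mathcal C$ be a set of essential curves such that, for all $\gamma,\gamma'\in\mathcal C$,
\[
i(\gamma,\Gamma)\leq k,\qquad\text{and}\qquad i(\lambda\gamma,\gamma')\leq k\ \text{ for some }\lambda\in\Lambda .
\]
Then the number of $\Lambda$-orbits meeting $\mathcal C$ is bounded in terms of $g$ and $k$.
\end{lemma}
\begin{proof}
For a curve $c$, let $d_c$ be the relative twisting about $c$ of two curves crossing $c$; see \cite[Section 2.4]{MM}, and use a flat metric on a torus. It satisfies the triangle inequality. Up to an absolute additive error, $d_c(\gamma,\gamma')\leq i(\gamma,\gamma')$, and $d_c(\gamma,\lambda\gamma)\geq|s_c|$ when $\lambda$ is a multitwist with exponent $s_c$ about $c$.

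Splitting $\mathcal C$ into at most $2^{3g}$ parts, we may assume all its curves cross the same set $J$ of isotopy classes of components of $\Gamma$. Fix $\gamma_0\in\mathcal C$, and replace each $\gamma\in\mathcal C$ with a $\Lambda$-translate satisfying $i(\gamma,\gamma_0)\leq k$. Given $\gamma,\gamma'\in\mathcal C$, choose $\lambda$ with $i(\lambda\gamma,\gamma')\leq k$. For $c\in J$,
\[
d_c(\gamma,\lambda\gamma)\leq d_c(\gamma,\gamma_0)+d_c(\gamma_0,\gamma')+d_c(\gamma',\lambda\gamma),
\]
so the exponent $s_c$ of $\lambda$ is bounded in terms of $k$. Hence
\[
i(\gamma,\gamma')\leq i(\lambda\gamma,\gamma')+\sum_{c\in J}|s_c|\,i(\gamma,c)\,i(c,\gamma')
\]
is bounded in terms of $g$ and $k$. By Juvan--Malni\v{c}--Mohar \cite{JMM}, a set of pairwise non-isotopic curves with uniformly bounded intersection numbers has size bounded in terms of the surface and that bound.
\end{proof}

\section{Planar surfaces}\label{sec:planar}

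\subsection{Existence}
Li \cite[Theorem 3]{Li2} proves the following; see also \cite[Lemma 11.1]{MSTW2}. If $U\subset\sphere$ is a union of disjoint handlebodies with $\partial$-irreducible exterior, then $E(U)$ contains a connected planar surface that is strongly irreducible, essential, or non-separating. In the first case, all its boundary curves bound essential disks in $U$. In the other two cases, all but at most one do. We extend this to arbitrary embeddings of $M$.

\begin{lemma}\label{lm:existence}
For every embedding $M\subset\sphere$, there is a connected planar surface $P\subset M$ that is essential or strongly irreducible. It has $n\geq2$ boundary curves, all essential in $\partial M$, and at least $n-1$ of them are meridians.
\end{lemma}
\begin{proof}
Let $W=\overline{\sphere-M}$. Call a curve on $\partial M$ \emph{null} if it is null-homotopic in $W$. By Dehn's lemma, the essential null curves are the meridians.

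\textbf{Case 1: some connected planar surface in $M$ has exactly one non-null boundary curve.}
Choose such a surface $P$ with the least number $n$ of boundary curves, and let $c_0$ be the non-null one. Since $M$ is $\partial$-irreducible, $n\geq2$. The surface $P$ is incompressible, for otherwise the piece containing $c_0$ after a compression would contradict the minimality. In particular, all its boundary curves are essential.

A $\partial$-compression along an arc joining two different boundary curves replaces them with their band sum. As at most one of them is non-null, the band sum is null if and only if both are. This again contradicts the minimality.

A $\partial$-compression along an arc joining a curve $c$ to itself splits $P$ into surfaces $P',P''$ with fewer boundary curves. It splits $c$ into $c'\subset\partial P'$ and $c''\subset\partial P''$, and if two of $c,c',c''$ are null, then so is the third. If $c=c_0$, one of $P',P''$ contradicts the minimality. If $c\neq c_0$, say $c_0\subset\partial P''$, then $c'$ is null by the minimality. So $c''$ is null, and $P''$ contradicts the minimality. Thus $P$ is essential.

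\textbf{Case 2: there is no such surface.}
Let $S\subset\sphere$ be a sphere transverse to $\partial M$. Every curve $c$ of $S\cap\partial M$ is null, by induction on the number of curves inside a disk of $S$ bounded by $c$. Indeed, the region of this disk adjacent to $c$ has all its other boundary curves null. If the region lies in $W$, then $c$ is null, and if it lies in $M$, then $c$ is null by the assumption of Case 2.

Applying this to the level spheres of a generic height function, we find disjoint null curves that cut $\partial M$ into disks, annuli and pairs of pants. Let $M_1$ be a component of $M$, and set $U=\overline{\sphere-M_1}$. The components of $U$ are irreducible, so they are handlebodies, and every curve bounding a disk in $U$ is null.

Apply Li's theorem to $U$. By the assumption of Case 2, all boundary curves of the resulting surface $P\subset M_1$ are null. Hence $P$ can be capped off to a sphere in $\sphere$, and it separates $M_1$. So $P$ is essential or strongly irreducible. In both cases its boundary curves are essential, and there are at least two because $M$ is $\partial$-irreducible.
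\end{proof}

\subsection{Intersections}
The next lemma uses the two-parameter method of \cite{GL,RS}. The two parameters are chosen independently, as in \cite{Li1}.

\begin{lemma}\label{lm:position}
There is an absolute constant $\kappa$ with the following property. Let each of $P,Q\subset M$ be essential or strongly irreducible, and let $\Gamma\subset\partial M$ be a multicurve transverse to their boundaries. If $P$ or $Q$ is strongly irreducible, assume it has a reducing disk on each side whose foot misses $\Gamma$. Then $P$ and $Q$ can be isotoped, keeping $|\partial P\cap\Gamma|$ and $|\partial Q\cap\Gamma|$ fixed, so that they are transverse, $\partial P\cap\partial Q$ misses $\Gamma$, and
\begin{enumerate}
\item every component of $P\cap Q$ inessential in $Q$ is inessential in $P$;
\item at most $\kappa$ components are essential in $Q$ and inessential in $P$.
\end{enumerate}
\end{lemma}
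\begin{proof}
Suppose $P$ is strongly irreducible, and let $D_+,D_-$ be the given disks on its $+$ and $-$ sides. Pick a point $z_\pm$ in the interior of $D_\pm$ if it is a compressing disk, and in the interior of its foot otherwise. By general position, $z_\pm$ lies neither on $Q$ nor on the given disks for $Q$. Push $P$ across $D_\pm$ until only a small subdisk around $z_\pm$ is left. This gives a product family of disjoint parallel surfaces $P_t$, $-1<t<1$, in a thin neighborhood of $P\cup D_+\cup D_-$. Since the feet miss $\Gamma$, we can keep $|\partial P_t\cap\Gamma|$ constant. If $P$ is essential, let the $P_t$ fill a thin product neighborhood of $P$. Define $Q_s$, $-1<s<1$, in the same way.

Taking the neighborhoods thin enough, we have the following when $P$ is strongly irreducible, and likewise for $Q$:
\begin{equation}\label{eq:ends}
\text{for $t$ near $\pm1$, $P_t$ has a reducing disk on its $\pm$ side missing all $Q_s$.}
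\end{equation}
Perturb the two families to be generic; see \cite{GL,RS,KS}. Then each pair $P_t,Q_s$ has at most two points of tangency, counting tangencies between the boundaries, and each point has one of finitely many local models. Consequently, there is an absolute bound $\kappa$ on the number of components of a nearby intersection that pass close to these points. Call a component of $P_t\cap Q_s$ \emph{regular} if it contains no point of tangency. Regular components persist under small changes of $(t,s)$.

Let $I_\pm$ be the set of $t$ such that, for some $s$, a regular component of $P_t\cap Q_s$ is the trace of a reducing disk on the $\pm$ side of $P_t$. These sets are open, and they are empty if $P$ is essential. Suppose $P$ is strongly irreducible. For fixed $t$, any two of the components in question are disjoint or equal, so $I_+\cap I_-=\emptyset$. By \eqref{eq:ends}, neither set is all of $(-1,1)$. In either case, there is a parameter $t_0\notin I_+\cup I_-$. Choose $s_0$ in the same way, with the roles of $P$ and $Q$ exchanged.

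No regular component of $P_{t_0}\cap Q_{s_0}$ is inessential in $P_{t_0}$ and essential in $Q_{s_0}$. Otherwise, take $t$ near $t_0$ with $P_t$ transverse to $Q_{s_0}$. The component persists, and by Lemma \ref{lm:innermost} some component of $P_t\cap Q_{s_0}$ is a trace for $Q_{s_0}$, contrary to the choice of $s_0$.

Now take $s$ near $s_0$ such that $Q_s$ is transverse to $P_{t_0}$ and $\partial P_{t_0}\cap\partial Q_s$ misses $\Gamma$. The pair $P_{t_0},Q_s$ satisfies (1) by Lemma \ref{lm:innermost} and the choice of $t_0$. All but at most $\kappa$ components of its intersection come from regular components of $P_{t_0}\cap Q_{s_0}$, and this gives (2).
\end{proof}

\subsection{Untangling}
We now count parallel arcs, in the tradition of \cite{GLi}, and use the $I$-bundle they span to reduce their number.

\begin{lemma}\label{lm:untangle}
Let $P\subset M$ be a connected planar surface with $n\geq2$ boundary curves. Let $Q$ be such a surface with $n'$ boundary curves, or a union of $n'$ disjoint annuli. Suppose $P,Q$ are transverse, all components of $P\cap Q$ are essential in $Q$, and all but at most $\kappa$ are essential in $P$. Let $\Gamma$ be a multicurve missing $\partial P\cap\partial Q$, and suppose $\partial P$ and $\partial Q$ have at most $e$ and $e'$ non-free edges, respectively.

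Then there is a homeomorphism $h$ of $M$, isotopic to a product of twists along annuli $A$ with $i(\partial A,\Gamma)=0$, such that $h(P)\cap Q$ consists of the circles of $P\cap Q$ and at most
\[
K_2(n+e)(n'+e')
\]
arcs, each parallel in $Q$ to an arc of $P\cap Q$.
\end{lemma}
\begin{proof}
Cut $P$ and $Q$ along $P\cap Q$. Call a piece a \emph{rectangle} if it is a disk bounded by two arcs of $P\cap Q$ and two edges, and call it \emph{good} if both edges are free. A \emph{strand} of $P$ is a component of the union of the arcs of $P\cap Q$ and the good rectangles in $P$. Strands of $Q$ are defined similarly.

Disjoint essential arcs in $P$ fall into at most $3n$ parallel classes. Two consecutive arcs in a class cobound a good rectangle, unless the region between them contains a non-free edge or one of the at most $\kappa$ components inessential in $P$. Hence $P$ has at most $3n+e+2\kappa$ strands. Similarly, $Q$ has at most $3n'+e'$ strands.

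The union of all strands is an $I$-bundle over a graph, in which the arcs of $P\cap Q$ are the fibers over the vertices. Its regular neighborhood $B$ in $M$ is an $I$-bundle over a compact surface $G$, and $B\cap\partial M$ is the associated $\partial I$-bundle. Since the latter is a double cover of $G$ embedded in $\partial M$, each component of $G$ has genus at most $g+1$. The surfaces $P\cap B$ and $Q\cap B$ are the unions of the fibers over systems $p,q\subset G$, with one component for each strand. The arcs of $P\cap Q$ are the fibers over $p\cap q$, and the circles of $P\cap Q$ miss $B$.

Apply Lemma \ref{lm:untangle_surface} to each component of $G$ to obtain $\psi$ with $|\psi(p)\cap q|\leq K_1|p||q|$. As $B$ is orientable, its restriction to a two-sided curve in $G$ is an annulus, and the Dehn twist about the curve lifts to a twist along this annulus. Thus $\psi$ lifts to a fiber-preserving homeomorphism of $B$, which extends by the identity to a homeomorphism $h$ of $M$. The arcs of $h(P)\cap Q$ are the fibers over $\psi(p)\cap q$, so they are as stated.

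Finally, $B\cap\partial M$ is a regular neighborhood of a graph made of free edges. Every curve in it can therefore be homotoped off $\Gamma$. This applies to the boundaries of the annuli used in $h$.
\end{proof}

\section{Meridians}\label{sec:meridians}

\subsection{A maximal system of annuli}
Call an annulus $A\subset M$ \emph{skew} if its boundary curves are essential and not isotopic in $\partial M$. As $M$ is $\partial$-irreducible, a skew annulus is essential, and $\sigma_A$ is trivial for every annulus that is not skew.

Choose a union $\Asys$ of disjoint skew annuli that maximizes the number of isotopy classes represented by its boundary curves. Discarding superfluous annuli, we may assume $|\Asys|\leq3g$. For the rest of the section, set $\Gamma=\partial\Asys$, and let $\Lambda\leq\MCG{\partial M}$ be generated by the $\sigma_A$ for all annuli $A$ with $i(\partial A,\Gamma)=0$.

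\begin{lemma}\label{lm:Lambda}
Every element of $\Lambda$ is a product of Dehn twists about components of $\Gamma$.
\end{lemma}
\begin{proof}
Let $A$ be a skew annulus with $\partial A\cap\Gamma=\emptyset$, and suppose a component $a$ of $\partial A$ is not isotopic to a component of $\Gamma$. After removing inessential circles, $A\cap\Asys$ consists of circles essential in both surfaces. It is non-empty by the maximality of $\Asys$. Follow $A$ from $a$ to the first of these circles, and then run parallel to $\Asys$ out to $\partial M$. This gives a skew annulus disjoint from $\Asys$ that has $a$ as a boundary curve, again contradicting the maximality.
\end{proof}

\subsection{Adapted surfaces}

\begin{lemma}\label{lm:adapted}
Let $P$ be a surface as in Lemma \ref{lm:existence}, with $n$ boundary curves. After replacing $P$ with its image under an element of $\Tw M$, we have
\begin{enumerate}
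\item $|\partial P\cap\Gamma|\leq K_3n$;
\item if $P$ is strongly irreducible, then it has a reducing disk on each side whose foot misses $\Gamma$.
\end{enumerate}
\end{lemma}
\begin{proof}
Call an image of $P$ under $\Tw M$ \emph{tight} if it is transverse to $\Asys$ and all components of the intersection are essential in $\Asys$. Since $\Asys$ is essential, Lemma \ref{lm:innermost} shows that they are then essential in the image of $P$ too. Tight images exist by Lemmas \ref{lm:position} and \ref{lm:cleaning}, applied with $Q=\Asys$ and the empty multicurve.

Replace $P$ with a tight image that minimizes first the number of arcs and then the number of circles in $P\cap\Asys$. Lemma \ref{lm:untangle}, again with the empty multicurve, gives a tight image with at most $3gK_2n$ arcs. This proves (1).

For (2), let $Y$ be the closure of one side of $P$. Each component $Z$ of $\Asys\cap Y$ is an annulus, or a rectangle with two opposite sides on $P$ and the other two on different components of $\Gamma$. Choose a reducing disk $D\subset Y$ transverse to $\Asys$ that minimizes $|D\cap\Asys|$. We are done if $D\cap\Asys=\emptyset$, so assume otherwise. The intersection contains no circle, because $\Asys$ is incompressible. By a \emph{corner} of $Z$ or $D$, we mean a point where it meets $\partial P$.

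\smallskip
\centerline{\textbf{Claim: no arc of $D\cap Z$ cuts off from $Z$ a disk with at most one corner.}}
Otherwise, surger $D$ along a minimal such disk. If the arc has both ends on $\partial M$, one of the two resulting disks has the same trace as $D$. If not, each of them meets $P$ in one circle or arc, and the trace of $D$ is obtained by joining these two, so one of them is essential. In both cases we obtain a reducing disk that contradicts the choice of $D$.

\smallskip
Choose an arc $\varepsilon\subset D\cap Z$, for some $Z$, that cuts off from $D$ a disk $D'$ with at most one corner and with interior disjoint from $\Asys$. If both ends of $\varepsilon$ were on $\partial M$, then $\varepsilon$ would be essential in $\Asys$ by the claim, and $D'$ would be a $\partial$-compressing disk for $\Asys$. So one of the following holds:
\begin{itemize}
\item[(a)] $Z$ is a rectangle, and $\varepsilon$ joins its two sides on $P$;
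\item[(b)] $Z$ is an annulus, and $\varepsilon$ joins two circles of $P\cap\Asys$;
\item[(c)] $Z$ is an annulus, and $\varepsilon$ joins a circle of $P\cap\Asys$ to $\Gamma$.
\end{itemize}
The frontier in $Y$ of a regular neighborhood of $Z\cup D'$ consists of a copy of $Z$ and some disks: two in case (a), and one in cases (b) and (c). Each of these disks misses $\Gamma$ and meets $P$ in a single arc or circle. If one of these arcs or circles is essential in $P$, we have the desired reducing disk.

Suppose they are all inessential in $P$, and isotope $P$ across $D'$. The components of $P\cap\Asys$ on $\partial Z$ are replaced with new ones that correspond to these arcs or circles, and hence are inessential in $P$. The other components do not change. By Lemma \ref{lm:cleaning}, the new components can be removed. The result is tight. It has fewer arcs in case (a), and no more arcs and fewer circles in cases (b) and (c). This contradicts the choice of $P$.
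\end{proof}

We call a surface satisfying (1) and (2) of Lemma \ref{lm:adapted} \emph{adapted}.

\begin{lemma}\label{lm:two_surfaces}
If $P,Q$ are adapted surfaces with $n,n'$ boundary curves, then there is $\lambda\in\Lambda$ with $i(\lambda(\partial P),\partial Q)\leq K_4nn'$.
\end{lemma}
\begin{proof}
Position $P$ and $Q$ by Lemma \ref{lm:position}. A non-free edge meets $\Gamma$, so $\partial P$ and $\partial Q$ have at most $K_3n$ and $K_3n'$ non-free edges, respectively. These bounds persist after we apply Lemma \ref{lm:cleaning}, and the hypotheses of Lemma \ref{lm:untangle} then hold. The resulting homeomorphism $h$ restricts on $\partial M$ to an element $\lambda\in\Lambda$, and
\[
|h(\partial P)\cap\partial Q|\leq2K_2(1+K_3)^2nn'.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{teo:meridian}}
For each embedding $f$ of $M$ in $\sphere$, take a surface from Lemma \ref{lm:existence}, and apply some $h_f\in\Tw M$ to obtain an adapted surface $P_f$ with $n_f$ boundary curves. At least $n_f/2$ of these curves are images of meridians of $f$ under $h_f$, and they lie in at most $3g$ isotopy classes. So some curve $\gamma_f$ is isotopic to at least $n_f/(6g)$ components of $\partial P_f$, and $h_f^{-1}(\gamma_f)$ is a meridian of $f$.

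Lemma \ref{lm:adapted} gives $i(\gamma_f,\Gamma)\leq6gK_3$. For two embeddings $f,f'$, Lemma \ref{lm:two_surfaces} gives $\lambda\in\Lambda$ with
\[
\frac{n_f}{6g}\cdot\frac{n_{f'}}{6g}\cdot i(\lambda\gamma_f,\gamma_{f'})\leq K_4n_fn_{f'},
\]
that is, $i(\lambda\gamma_f,\gamma_{f'})\leq36g^2K_4$. By Lemmas \ref{lm:Lambda} and \ref{lm:count}, the curves $\gamma_f$ lie in a number of $\Lambda$-orbits bounded in terms of $g$. Let $\mathcal S$ contain one curve from each of these orbits. Every element of $\Lambda$ is induced by twists along annuli, and twists along disks act trivially on $\partial M$, so $\mathcal S$ has the required property.\qed

\section{Exteriors}\label{sec:exteriors}

\subsection{Compression bodies}
Let $C$ be a connected compression body, possibly a handlebody or a product. We assume $\partial_+C$ has genus at most $g$ and $\partial_-C$ contains no sphere. Let $\mathcal H(C)\leq\MCG{\partial_+C}$ be the group induced by the orientation-preserving homeomorphisms of $C$ that fix $\partial_-C$ pointwise. Let $\mathcal T(C)\leq\mathcal H(C)$ be generated by the $\sigma_A$ for disks and annuli $A\subset C$ with $\partial A\subset\partial_+C$.

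\begin{lemma}\label{lm:compression_body}
The index of $\mathcal T(C)$ in $\mathcal H(C)$ is bounded in terms of $g$. So is the number of $\mathcal T(C)$-orbits of essential curves on $\partial_+C$ that bound a disk in $C$, or that cobound an annulus with a given essential curve $c\subset\partial_-C$.
\end{lemma}
\begin{proof}
Cap off each component of $\partial_-C$ with a compact orientable, irreducible, $\partial$-irreducible, anannular $3$-manifold having that surface as its boundary; these exist by \cite{Mye}. Call the result $\widehat C$. Elements of $\mathcal H(C)$ extend over $\widehat C$. Disks and incompressible annuli in $\widehat C$ can be isotoped into $C$, and the boundary curves of a compressible annulus bound disks. Hence $\Tw{\widehat C}$ induces $\mathcal T(C)$ on $\partial_+C$, and the index is finite by Lemma \ref{lm:finite_index}. It is bounded in terms of $g$, since there are only finitely many homeomorphism types of $C$.

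It remains to count $\mathcal H(C)$-orbits. An essential disk cuts $C$ into one or two compression bodies. The orbit of its boundary is determined by their genera and by the partition of the components of $\partial_-C$ between them.

Given an annulus joining $c$ to $\partial_+C$, an outermost arc argument gives a minimal complete disk system disjoint from it. So $C$ is obtained from $\partial_-C\times[0,1]$ by attaching at most $g$ one-handles to $\partial_-C\times\{1\}$, and the annulus is $c\times[0,1]$. The orbit of $c\times\{1\}$ is determined by the components of $(\partial_-C-c)\times\{1\}$ to which the ends of the handles are attached. In both cases, the number of possibilities is bounded in terms of $g$.
\end{proof}

\subsection{Gluings}
Let $X$ be a compact oriented $3$-manifold with no sphere in its boundary. A \emph{gluing} of $X$ is an orientation-reversing involution $\varphi$ of $\partial X$ that preserves no component and satisfies $X/\varphi\cong\sphere$. Gluings are considered up to isotopy. The image $\Sigma$ of $\partial X$ is a closed surface with exterior $X$, and we assume its genus is at most $g$.

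Twisting $\Sigma$ changes $\varphi$ by Dehn twists, so twist classes of gluings are defined. Disks and annuli in $X$ are twisting surfaces, with $\Sigma_0=\Sigma$. Hence $\varphi$ and $h\varphi h^{-1}$ lie in the same class for $h\in\Tw X$.

By the \emph{handlebody case}, we mean that $X=E\sqcup V$, with $E$ connected and $V$ a union of handlebodies.

\begin{lemma}\label{lm:pairs}
Suppose $\partial X\neq\emptyset$. There is a set $\mathcal P$ of at most $K_5$ pairs $(\gamma,\delta)$ of essential curves on $\partial X$, with $\delta$ bounding a disk in $X$, such that every gluing is conjugate under $\Tw X$ to one satisfying $\varphi(\gamma)=\delta$ for some $(\gamma,\delta)\in\mathcal P$. In the handlebody case, we may take $\delta\subset\partial V$.
\end{lemma}
\begin{proof}
We induct on the genus of $\Sigma$. There are at most $(2g)!$ ways to pair the components of $\partial X$, so we may restrict to gluings that induce a fixed pairing.

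\textbf{Case 1: $X$ contains an essential sphere $S$.}
For each gluing, $S$ splits $\Sigma$ into two non-empty parts, and the splitting depends only on the pairing. Let $X_1$ be the part of $X$ lying on one side of $S$, with $S$ capped off by a ball. Each gluing of $X$ restricts to a gluing of $X_1$, of smaller genus. Disks and annuli in $X_1$ can be moved off the ball, so the set of pairs for $X_1$ works for $X$. In the handlebody case, $S\subset E$ and $X_1$ is again of that form.

\textbf{Case 2: all components of $X$ are handlebodies.}
Then $X=X_1\sqcup X_2$ and $\Sigma$ is a Heegaard surface; in the handlebody case, take $X_2=V$. By Waldhausen \cite{Wal}, Heegaard splittings of $\sphere$ of the same genus are isotopic. So there is a curve $\gamma_0\subset\partial X_1$ such that every gluing takes some curve in the $\mathcal H(X_1)$-orbit of $\gamma_0$ to the boundary of an essential disk in $X_2$. Apply Lemma \ref{lm:compression_body} to $X_1$ and to $X_2$.

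\textbf{Case 3: the components of $X$ are irreducible, and not all are handlebodies.}
Let $C$ be the characteristic compression body of $X$ \cite{Bon}, which has one component for each component of $\partial X=\partial_+C$. Then $M=\overline{X-C}$ is as in Theorem \ref{teo:meridian}, with boundary $\partial_-C$ of genus at most $2g$. Let $\mathcal S$ be the set of curves given by that theorem.

A gluing $\varphi$ embeds $M$ in $\sphere$ with complement $W=C/\varphi$. An annulus in $M$ extends across $C$ by vertical annuli that avoid the one-handles, so a twist of $M$ along it extends to a twist of $X$. After conjugating $\varphi$ by an element of $\Tw X$, we may therefore assume that some $c\in\mathcal S$ bounds a disk in $W$.

The component of $W$ containing this disk has a Heegaard splitting $C_1\cup_\varphi C_2$, where $C_1,C_2$ are distinct components of $C$ and $c\subset\partial_-C_1$. By Scharlemann's strong Haken theorem \cite{Sch}, any $\partial$-reducing disk in a compact orientable $3$-manifold with only separating spheres can be isotoped, relative to its boundary, to meet a given Heegaard surface in a single circle. So our disk becomes the union of an annulus in $C_1$, joining $c$ to a curve $\gamma\subset\partial_+C_1$, and a disk in $C_2$ bounded by $\delta=\varphi(\gamma)$. These curves are essential, because $\partial_-C_1$ is incompressible in $C_1$.

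By Lemma \ref{lm:compression_body}, twists supported in $C_1$ move $\gamma$ into a list of bounded size depending only on $c$. Independently, twists supported in $C_2$ move $\delta$ into a list of bounded size. This gives $\mathcal P$. In the handlebody case, $M\subset E$, so $\gamma\subset\partial E$ and $\delta\subset\partial V$.
\end{proof}

\begin{theorem}\label{teo:gluing}
The gluings of $X$ form at most $(2K_5)^{2g}$ twist classes. In the handlebody case, this remains true if we allow only constituents of the form $\partial V_0$, with $V_0$ a constituent of $V$.
\end{theorem}
\begin{proof}
Let $r=\sum_j(2g_j-1)\leq2g$, where the $g_j$ are the genera of the components of $\Sigma$. We show by induction on $r$ that there are at most $(2K_5)^r$ classes. If $r=0$, then $X=\sphere$ and there is nothing to prove.

By Lemma \ref{lm:pairs}, it suffices to consider gluings with $\varphi(\gamma)=\delta$, for one of at most $K_5$ pairs $(\gamma,\delta)$. Up to isotopy, there are two possibilities for the restriction of $\varphi$ to $\rnbhd\gamma$. Fix the pair, the restriction, and a disk $D\subset X$ bounded by $\delta$. We must show that the gluings with these data lie in at most $(2K_5)^{r-1}$ classes.

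Form $X'$ from $X$ by removing $\rnbhd D$ and attaching it as a two-handle along $\gamma$. If $\gamma$ lies on a torus, two boundary spheres appear, and we glue them together. The manifold $X'$ is determined by the data. Each $\varphi$ induces a gluing $\varphi'$ of $X'$, whose surface $\Sigma'$ is $\Sigma$ compressed along $D$. The value of $r$ decreases, so these gluings lie in at most $(2K_5)^{r-1}$ classes. It remains to prove that $\varphi_1,\varphi_2$ lie in the same class whenever $\varphi_1',\varphi_2'$ do.

A constituent of $\Sigma'$ is a constituent of $\Sigma$. The compression leaves at most two disks as scars on $\Sigma'$, and the boundary of any twisting surface for $\Sigma'$ can be isotoped off them. It is then a twisting surface for $\Sigma$. So a sequence of twists from $\varphi_1'$ to $\varphi_2'$ lifts to a sequence of twists from $\varphi_1$ to a gluing $\varphi_3$ with the same data, such that $\varphi_3'$ is isotopic to $\varphi_2'$.

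The gluings $\varphi_3$ and $\varphi_2$ thus differ by a homeomorphism of $\Sigma$, supported away from $\rnbhd\gamma$, that becomes isotopic to the identity on $\Sigma'$. By the Birman exact sequence \cite[Section 4.2]{FM}, it is a product of powers of $T_\gamma$ and maps $T_aT_b^{-1}$, where $a,b$ miss the scars and cobound an annulus in $\Sigma'$. The former are realized by twisting along $D$. The latter are realized by twisting along that annulus, pushed slightly off $\Sigma'$. Hence $\varphi_3$ and $\varphi_2$ lie in the same class.

In the handlebody case, $D\subset V$. So $\Sigma'$ bounds a constituent of $V$, and $X'$ is again in the handlebody case. The same induction proves the second assertion.
\end{proof}

\subsection{Proofs of Theorems \ref{teo:surface} and \ref{teo:handlebody}}
The exterior of a closed surface of genus $g$ has at most $g+1$ components. Every surface with exterior homeomorphic to $X$ arises from a gluing for one of the orientations of $X$, and a gluing determines the surface up to isotopy. Theorem \ref{teo:surface} therefore holds with
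\[
N(g)=2^{g+1}(2K_5)^{2g}.
\]

For Theorem \ref{teo:handlebody}, note that $\partial E$ determines the homeomorphism type of $V$, and apply the second assertion of Theorem \ref{teo:gluing} to $X=E\sqcup V$. A twisting surface for the constituent $\partial V_0$ lies in $V_0$ or in $E(V_0)$. In the first case, it is properly embedded in $V$, so $\sigma_A$ extends over $V$ and the handlebody-link does not change. The second case is the move described in Section \ref{sec:intro}.\qed

\section{Finiteness}\label{sec:finiteness}

\subsection{Finiteness criteria}
Fix an orientation of $E$. A \emph{filling} of $E$ is a gluing of $E\sqcup V$, considered up to orientation-preserving homeomorphisms of $V$. Twisting along a surface in $V_0$ does not change the filling. So by Theorem \ref{teo:gluing}, the fillings form at most $N(g)/2$ classes under twisting along surfaces in the exteriors $E(V_0)$.

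\begin{proof}[Proof of Theorem \ref{teo:dichotomy}]
Since $E$ has no essential disk or annulus, $\Tw E$ acts trivially on $\partial E$. By Lemma \ref{lm:finite_index}, the image of $\MCG E$ in $\MCG{\partial E}$ is finite. Hence each handlebody-link arises from only finitely many fillings.

If a twisting surface $A$ is not effective, then $\sigma_A$ extends over $V$, and twisting along $A$ does not change the filling. So if no handlebody-link with exterior $E$ has an effective twisting surface, each class consists of a single filling. Allowing for the two orientations of $E$, there are then at most $N(g)$ handlebody-links.

Suppose now that $A$ is effective. We use the following theorem of McCullough \cite{McC}. If a product of non-zero powers of Dehn twists about disjoint, essential, pairwise non-isotopic curves extends over a compact orientable $3$-manifold, then each curve bounds a disk or cobounds an incompressible annulus with another of the curves. It follows that no non-zero power of $\sigma_A$ extends over $V$. The fillings obtained by regluing with $\sigma_A^k$, $k\in\mathbb Z$, are therefore distinct, and they give infinitely many handlebody-links.
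\end{proof}

The next criterion places no condition on the exterior of $V$ itself.

\begin{corollary}\label{cor:rigid}
Among the handlebody-links $V$ of genus $g$ with a given exterior, at most $N(g)$ have the property that no $E(V_0)$, with $V_0\neq V$ a constituent, contains an essential disk or annulus.
\end{corollary}
\begin{proof}
Let $V$ have this property, and let $h$ be a twist of $E(V_0)$ along a twisting surface. If $V_0=V$, the move does not change $V$. Otherwise, $h$ is isotopic to the identity on $\partial V_0$. It then extends to an orientation-preserving homeomorphism of $\sphere$ that carries $V$ to $V_0\cup h(V-V_0)$. As twisting is reversible, the twist class of $V$ is a single isotopy class, and Theorem \ref{teo:handlebody} applies.
\end{proof}

\subsection{Examples}
Let $V$ be a hyperbolic handlebody-knot. The two classical twists for links both give effective twisting surfaces.

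Suppose some constituent $V_0$ is an unknotted solid torus, and let $A$ be a meridian disk of $E(V_0)$. Then $\partial A$ is non-zero in $H_1(V)$, so $A$ is effective.

Suppose instead that some constituent $V_0$ consists of two solid tori, joined by an annulus $A\subset E(V_0)$ whose boundary curves bound no disks in $V_0$. In genus two, $A$ would be a type $3$-$3$ annulus, as studied in \cite{Wan}, if it missed the one-handle $V-V_0$. The two curves of $\partial A$ are linearly independent in $H_1(V)$, so $A$ is effective.

In both cases, Theorem \ref{teo:dichotomy} shows that infinitely many handlebody-knots have the exterior of $V$. By Theorem \ref{teo:handlebody}, all of them are obtained by twisting from at most $N(g)$ handlebody-knots.

\begin{thebibliography}{99}

\bibitem{BPW} G. Bellettini, M. Paolini, Y.-S. Wang, \emph{On closed oriented surfaces in the 3-sphere}, arXiv:1902.05030.

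\bibitem{Bon} F. Bonahon, \emph{Cobordism of automorphisms of surfaces}, Ann. Sci. \'Ecole Norm. Sup. \textbf{16} (1983).

\bibitem{FM} B. Farb, D. Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem{FK} K. Funayoshi, Y. Koda, \emph{Extending automorphisms of the genus-2 surface over the 3-sphere}, Q. J. Math. \textbf{71} (2020).

\bibitem{Gor} C. McA. Gordon, \emph{Links and their complements}, Contemp. Math. \textbf{314} (2002).

\bibitem{GLi} C. McA. Gordon, R. A. Litherland, \emph{Incompressible planar surfaces in 3-manifolds}, Topology Appl. \textbf{18} (1984).

\bibitem{GL} C. McA. Gordon, J. Luecke, \emph{Knots are determined by their complements}, J. Amer. Math. Soc. \textbf{2} (1989).

\bibitem{HM} S. Hong, D. McCullough, \emph{Mapping class groups of 3-manifolds, then and now}, Contemp. Math. \textbf{597} (2013).

\bibitem{JMM} M. Juvan, A. Malni\v{c}, B. Mohar, \emph{Systems of curves on surfaces}, J. Combin. Theory Ser. B \textbf{68} (1996).

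\bibitem{KOm} R. Kobayashi, G. Omori, \emph{An infinite presentation for the twist subgroup of the mapping class group of a compact non-orientable surface}, arXiv:2009.02022.

\bibitem{KS} T. Kobayashi, O. Saeki, \emph{The Rubinstein--Scharlemann graphic of a 3-manifold as the discriminant set of a stable map}, Pacific J. Math. \textbf{195} (2000).

\bibitem{KO} Y. Koda, M. Ozawa, with an appendix by C. Gordon, \emph{Essential surfaces of non-negative Euler characteristic in genus two handlebody exteriors}, Trans. Amer. Math. Soc. \textbf{367} (2015).

\bibitem{KOW} Y. Koda, M. Ozawa, Y.-S. Wang, \emph{On symmetry and exterior problems of knotted handlebodies}, arXiv:2506.06713.

\bibitem{Lac} M. Lackenby, \emph{Attaching handlebodies to 3-manifolds}, Geom. Topol. \textbf{6} (2002).

\bibitem{LL} J. H. Lee, S. Lee, \emph{Inequivalent handlebody-knots with homeomorphic complements}, Algebr. Geom. Topol. \textbf{12} (2012).

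\bibitem{Li1} T. Li, \emph{Saddle tangencies and the distance of Heegaard splittings}, Algebr. Geom. Topol. \textbf{7} (2007).

\bibitem{Li2} T. Li, \emph{Thin position and planar surfaces for graphs in the 3-sphere}, Proc. Amer. Math. Soc. \textbf{138} (2010).

\bibitem{Lic} W. B. R. Lickorish, \emph{On the homeomorphisms of a non-orientable surface}, Proc. Cambridge Philos. Soc. \textbf{61} (1965).

\bibitem{Mar} B. Martelli, \emph{Links, two-handles, and four-manifolds}, Int. Math. Res. Not. (2005).

\bibitem{MM} H. Masur, Y. Minsky, \emph{Geometry of the complex of curves II: hierarchical structure}, Geom. Funct. Anal. \textbf{10} (2000).

\bibitem{MSTW1} J. Matou\v{s}ek, E. Sedgwick, M. Tancer, U. Wagner, \emph{Untangling two systems of noncrossing curves}, Israel J. Math. \textbf{212} (2016).

\bibitem{MSTW2} J. Matou\v{s}ek, E. Sedgwick, M. Tancer, U. Wagner, \emph{Embeddability in the 3-sphere is decidable}, J. ACM \textbf{65} (2018); arXiv:1402.0815.

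\bibitem{McC} D. McCullough, \emph{Homeomorphisms which are Dehn twists on the boundary}, Algebr. Geom. Topol. \textbf{6} (2006).

\bibitem{Mot} M. Motto, \emph{Inequivalent genus two handlebodies in $S^3$ with homeomorphic complement}, Topology Appl. \textbf{36} (1990).

\bibitem{Mye} R. Myers, \emph{Excellent 1-manifolds in compact 3-manifolds}, Topology Appl. \textbf{49} (1993).

\bibitem{RS} H. Rubinstein, M. Scharlemann, \emph{Comparing Heegaard splittings of non-Haken 3-manifolds}, Topology \textbf{35} (1996).

\bibitem{Sch} M. Scharlemann, \emph{The strong Haken theorem}, Algebr. Geom. Topol. \textbf{24} (2024).

\bibitem{Stu} M. Stukow, \emph{The twist subgroup of the mapping class group of a nonorientable surface}, Osaka J. Math. \textbf{46} (2009).

\bibitem{Suz} S. Suzuki, \emph{On surfaces in 3-sphere: prime decompositions}, Hokkaido Math. J. \textbf{4} (1975).

\bibitem{Wal} F. Waldhausen, \emph{Heegaard-Zerlegungen der 3-Sph\"are}, Topology \textbf{7} (1968).

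\bibitem{Wan} Y.-S. Wang, \emph{Rigidity and symmetry of cylindrical handlebody-knots}, arXiv:2109.10609.

\bibitem{Whi} J. H. C. Whitehead, \emph{On doubled knots}, J. London Math. Soc. \textbf{12} (1937).

\end{thebibliography}

\end{document}
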